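\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\setlist[enumerate]{label=(\alph*),nosep}
\newtheorem{Mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\PP}{\mathbb P}
\newcommand{\rH}{\mathrm H}\newcommand{\Hev}{\mathrm H^{\mathrm{ev}}}
\newcommand{\NE}{\mathsf{NE}}\newcommand{\Eu}{\mathsf{Eu}}\newcommand{\Aff}{\mathsf A}
\newcommand{\one}{\mathbf 1}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
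\newcommand{\exend}{\hfill$\diamond$}

\begin{document}
\title{On the rationality of hypersurfaces in toric fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth big and nef divisor in a smooth projective complex toric fourfold $Y$, and assume that $\rH^2(Y,\Q)\to\rH^2(X,\Q)$ is onto. We prove that $X$ is rational if and only if its Newton polytope has a lattice projection onto the unit segment or onto twice the standard tetrahedron. Thus $X$ is rational exactly when a monomial change of coordinates makes its equation linear in one variable or quadratic in three. The obstruction is an exponent of the generic quantum connection of $X$, which we compute from a Newton filtration on the mirror.

This decides the rationality of every nondegenerate hypersurface in $(\C^*)^4$ whose polytope has primitive edges or defines a toric variety with isolated singularities. Empty $4$-simplices and cyclic covers of $\PP^3$ branched along five planes are among the applications.
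\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Prelude}

A complex Laurent polynomial $f$ that is nondegenerate with respect to its Newton polytope $\Delta$ defines a smooth hypersurface $Z(f)$ in a torus. Much of the geometry of $Z(f)$ can be read from $\Delta$, including its Hodge numbers \cite{DK} and its Kodaira dimension \cite{Bat20}. In low dimension the same is true of rationality. A curve $Z(f)$ is rational exactly when $\Delta$ has no interior lattice point. By Castelnuovo's criterion, a surface $Z(f)$ is rational exactly when the Fine interior of $\Delta$ is empty.

No such criterion has been available for threefolds. This class contains the cubic threefold \cite{CG72}, the quartic threefold \cite{IM}, and infinitely many families of conic bundles and del Pezzo fibrations. Nicaise--Ottem \cite{NO} posed the problem in terms of $\Delta$, and Moe \cite{Moe} developed it further. Their method subdivides $\Delta$ and proves stable irrationality for very general $f$, once a piece of the subdivision is known to be stably irrational. As noted in \cite{Moe}, it does not apply to empty simplices, which cannot be subdivided.

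We give a necessary and sufficient condition for rationality in dimension three, under a Lefschetz hypothesis on divisor classes. The condition applies to every smooth member of the linear system.

\subsection*{The classification}

Let $\Delta$ be a four-dimensional polytope with vertices in a lattice $M\cong\Z^4$. We say that $\Delta$ \emph{projects onto} a polytope $\Delta'\subset\R^k$ if some surjective affine map $M\to\Z^k$ takes $\Delta$ onto $\Delta'$. It has \emph{width one} if it projects onto $[0,1]$. Put $2\Delta_3=\operatorname{conv}(0,2e_1,2e_2,2e_3)$.

Let $Y$ be a smooth projective toric fourfold, $L$ a big and nef line bundle with polytope $\Delta$, and $X\in|L|$ a smooth divisor. Our hypothesis is
\begin{quote}
\textup{(H)}\quad\emph{the restriction map $\rH^2(Y,\Q)\to\rH^2(X,\Q)$ is surjective.}
\end{quote}
It holds automatically when $L$ is ample.

\begin{Mtheorem}[=Theorem~\ref{thm:main}]\label{thm:A}
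Assume \textup{(H)}. The following are equivalent:
\begin{enumerate}
\item $X$ is rational;
\item $K_Y+2X$ is not big;
\item $\Delta$ has width one or projects onto $2\Delta_3$.
\end{enumerate}
\end{Mtheorem}

Hypothesis (H) can be checked on the edges of $\Delta$. Call $\Delta$ \emph{admissible} if each edge is primitive (of lattice length one) or has a unimodular normal cone.

\begin{Mtheorem}[=Corollary~\ref{cor:polytope}]\label{thm:B}
Let $f$ be nondegenerate with admissible Newton polytope $\Delta$. Then $Z(f)$ is rational if and only if $\Delta$ has width one or projects onto $2\Delta_3$. If $\Delta$ is a simplex with primitive edges, for instance an empty simplex, then $Z(f)$ is rational if and only if $\Delta$ has width one.
\end{Mtheorem}

Both theorems are false without their hypotheses (Example~\ref{ex:fail}), and we do not classify the remaining polytopes. For these we prove one implication: if $\Delta$ contains an admissible $4$-polytope with neither projection, then $Z(f)$ is irrational for very general $f$ (Corollary~\ref{cor:contain}).

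\subsection*{Exponents of the quantum connection}

The obstruction belongs to the theory of atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}, which combines weak factorization with Iritani's blowup formula \cite{Iri23}. Cai \cite{Cai} and Carazolli--Cavenaghi--Katzarkov--Kontsevich--Martins \cite{CCKKM} used the exponents of the quantum connection modulo $\Z$ to treat cubic and Gushel--Mukai threefolds. Cai--Harder--Lee \cite{CHL} treated weighted complete intersection fourfolds, and atoms of toric complete intersections are studied in \cite{BGKM}. The idea that the exponents themselves measure a dimension also comes from this theory; see \cite{KS} and \cite[Chapter~9]{Lec}.

We use the exponents as rational numbers. A rational threefold has no exponent below $-1/2$ (Proposition~\ref{prop:obstruction}). Set
\[
a(\Delta)=\min\{s\ge1 : K_Y+sL\text{ is pseudoeffective}\}.
\]
Our main computation shows that, if $a(\Delta)<2$, then $X$ has an exponent at most $a(\Delta)-5/2$. The computation takes place at the generic point of big quantum cohomology. It requires no positivity of $-K_X$ and no knowledge of the eigenvalues of quantum multiplication. A separate elementary argument identifies the polytopes with $a(\Delta)\ge2$.

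\subsection*{Cyclic covers}

The following application concerns threefolds that depend only on discrete data. The analogous surfaces were studied by Koll\'ar \cite{Kol08} and Urz\'ua--Y\'a\~nez \cite{UY}.

\begin{Mtheorem}[=Theorem~\ref{thm:cyclic}]
Let $n\ge2$ and $\mu_0,\dots,\mu_4\in\N$ satisfy $n\mid\sum\mu_i$ and $\gcd(n,\mu_i,\mu_j,\mu_k)=1$ for distinct $i,j,k$. The cyclic cover
\[
y^n=x_0^{\mu_0}\cdots x_4^{\mu_4}\qquad\text{of}\qquad\{x_0+\dots+x_4=0\}\cong\PP^3
\]
is rational if and only if $n$ divides some $\mu_i$ or some $\mu_i+\mu_j$ with $i\ne j$.
\end{Mtheorem}

\section{Toric hypersurfaces}\label{sec:toric}

This section contains the combinatorial half of the classification. Hypothesis (H) is not assumed. We follow \cite{CLS} for toric geometry.

\subsection{The cone of affine functions}

Let $\Aff\cong\Z^5$ be the lattice of affine functions $M\to\Z$, and let $\one\in\Aff$ be the constant function $1$. Put
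\[
C=\{m\in\Aff_\R: m\ge0\text{ on }\Delta\},\qquad P=C\cap\Aff .
\]
The fan $\Sigma$ of $Y$ refines the normal fan of $\Delta$. Let $v_1,\dots,v_r$ be its primitive ray generators and $D_1,\dots,D_r$ the corresponding divisor classes. Define
\[
b_0=\one,\qquad b_\rho=v_\rho-\min\nolimits_\Delta v_\rho\quad(\rho\ge1),\qquad D_0=-L .
\]
The function $v\mapsto\min_\Delta v$ is linear on each cone of $\Sigma$. Hence every $m\in P$ has a unique expression
\[
m=\sum_{\rho=0}^r\kappa_\rho(m)\,b_\rho,\qquad\kappa(m)\in\N^{r+1},
\]
such that the $v_\rho$ with $\rho\ge1$ and $\kappa_\rho(m)>0$ span a cone of $\Sigma$. The linear relations among $D_0,\dots,D_r$ are exactly
\begin{equation}\label{eq:linear}
\sum_{\rho=0}^r\ell(b_\rho)D_\rho=0,\qquad\ell\in\Aff_\R^\vee .
\end{equation}
Dually, $\beta_\rho=D_\rho\cdot\beta$ identifies $\rH_2(Y,\Z)$ with $\{\beta\in\Z^{r+1}:\sum\beta_\rho b_\rho=0\}$.

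\begin{definition}
The \emph{Newton degree} of $m\in C$ is
\[
\nu(m)=\min\{\ell(m):\ell\in\Aff_\R^\vee,\ \ell\ge1\text{ on }P\smallsetminus0\}.
\]
\end{definition}

Let $\Gamma$ be the convex hull of $P\smallsetminus0$. Its vertices are among the $b_\rho$, since these generate $P$. The cones over its compact faces subdivide $C$; we call them \emph{Newton cones}. On the cone over a compact facet $\delta$, the function $\nu$ equals the linear form $\ell_\delta$ that takes the value $1$ on $\delta$. Therefore $\nu(P)\subset\frac1e\N$ for some integer $e\ge1$, $\nu\ge1$ on $P\smallsetminus0$, and
\[
\nu(m+m')\ge\nu(m)+\nu(m'),
\]
with equality exactly when $m$ and $m'$ lie in a common Newton cone.

\begin{lemma}\label{lem:big}
We have $a(\Delta)=\nu(\one)$. The class $K_Y+2L$ is big if and only if $a(\Delta)<2$.
\end{lemma}

\begin{proof}
The classes $D_1,\dots,D_r$ generate the pseudoeffective cone, and their sum is $-K_Y$. By \eqref{eq:linear}, $K_Y+sL$ is pseudoeffective if and only if some $\ell$ satisfies $\ell(\one)=s$ and $\ell(b_\rho)\ge1$ for all $\rho\ge1$. For $s\ge1$ these inequalities say that $\ell\ge1$ on $P\smallsetminus0$. This gives the first claim. The second follows because $L$ is big.
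\end{proof}

Up to truncation at $1$, the number $a(\Delta)$ is Batyrev's minimal multiplier \cite{Bat23}, also called the Fine $\Q$-codegree \cite{GH}.

\begin{example}\label{ex:degree}
For hypersurfaces of degree $d\le5$ in $\PP^4$, the cone $C$ is the positive orthant, $\one=\frac1d(1,\dots,1)$, and $\Aff=\Z^5+\Z\one$. The Newton degree is the sum of the coordinates, so $a(\Delta)=5/d$.\exend
\end{example}

\subsection{The polytopes with $a(\Delta)\ge2$}

The next proof starts from the kind of linear relation used to find Cayley structures in \cite{DHNP,GH}.

\begin{proposition}\label{prop:comb}
We have $a(\Delta)\ge2$ if and only if $\Delta$ has width one or projects onto $2\Delta_3$.
\end{proposition}

\begin{proof}
If $\Delta$ has width one, then $\one$ is a sum of two nonzero elements of $P$. If $\Delta$ projects onto $2\Delta_3$, then $2\cdot\one$ is a sum of four. In both cases $\nu(\one)\ge2$.

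Conversely, suppose that $\nu(\one)\ge2$ and that $\Delta$ does not have width one. The latter assumption says:
\begin{equation}\label{eq:wide}
\max\nolimits_\Delta m-\min\nolimits_\Delta m\ge2\quad\text{for every nonconstant }m\in\Aff .
\end{equation}
Carath\'eodory's theorem, applied to a Newton cone containing $\one$, gives
\[
\one=\lambda_1m_1+\dots+\lambda_km_k,\qquad\lambda_1\ge\dots\ge\lambda_k>0,\qquad\sum\lambda_i=\nu(\one)\ge2,
\]
where the $m_i$ are linearly independent vertices of $\Gamma$ and $k\le5$. No $m_i$ is constant, because $\nu(m_i)=1<\nu(\one)$. By \eqref{eq:wide}, each $m_i$ takes a value at least $2$ on $\Delta$. Hence $\lambda_i\le1/2$ for all $i$, and $k\ge4$.

Suppose $\lambda_3\le1/3$. Then $\sum\lambda_i\ge2$ forces $\lambda=(\frac12,\frac12,\frac13,\frac13,\frac13)$, so
\[
3(m_1+m_2)=6\cdot\one-2(m_3+m_4+m_5).
\]
Thus $(m_1+m_2)/2$ belongs to $\Aff$. It is nonconstant and takes values in $[0,1]$ on $\Delta$, contrary to \eqref{eq:wide}.

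So $\lambda_3>1/3$. Then $m_1+m_2+m_3<3$ on $\Delta$, and by integrality at the vertices
\[
m_0:=2\cdot\one-m_1-m_2-m_3\in P .
\]
Since $k\ge4$, the functions $\one,m_1,m_2,m_3$ are linearly independent. By \eqref{eq:wide}, each of $m_0,\dots,m_3$ takes the value $2$ at some vertex of $\Delta$. Therefore $\pi=(m_1,m_2,m_3)$ maps $\Delta$ onto $2\Delta_3$, and $\pi(M)$ contains $0,2e_1,2e_2,2e_3$.

It remains to show that $\pi(M)=\Z^3$, that is, that $\one,m_1,m_2,m_3$ span a saturated sublattice of $\Aff$. Suppose $c_0\one+\sum_{i=1}^3c_im_i\in\Aff$. Evaluating over the four vertices of $2\Delta_3$ gives $c_0\in\Z$ and $2c_i\in\Z$. If $J=\{i:c_i\notin\Z\}$ were nonempty, then $\frac12\sum_{i\in J}m_i$ would belong to $\Aff$ and violate \eqref{eq:wide}.
\end{proof}

\subsection{Nondegenerate hypersurfaces}

A Laurent polynomial $f$ with Newton polytope $\Delta$ is \emph{nondegenerate} if, for every face $F$ of $\Delta$, the terms of $f$ supported on $F$ define a smooth subscheme of the torus. A general $f$ has this property. The closure of $Z(f)$ in $Y$ is then a smooth connected member of $|L|$, transverse to all torus orbits.

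\begin{proposition}\label{prop:rational}
If $\Delta$ has width one or projects onto $2\Delta_3$, then every smooth member of $|L|$ is rational.
\end{proposition}

\begin{proof}
Rationality specializes in smooth proper families \cite{KT}, so it suffices to treat $Z(f)$ with $f$ nondegenerate. In the first case $f$ is linear in one of the coordinates of the torus, and $Z(f)$ is rational.

In the second case $Z(f)$ is birational to a quadric in $\PP^3$ over $\C(x)$ whose four diagonal coefficients are nonzero. If its rank is at least three, it has a smooth rational point by Tsen's theorem, so it is rational. Suppose the rank is at most two. Over the algebraic closure the equation is then $hh'$, where the linear forms $h,h'$ have no zero coefficient. By generic smoothness, $\{h=h'=0\}$ misses the torus. It is therefore a line in a coordinate plane. On that plane $h$ and $h'$ are proportional, which contradicts nondegeneracy along the corresponding face of $\Delta$.
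\end{proof}

\begin{lemma}\label{lem:lefschetz}
If $\Delta$ is admissible, then $Y$ can be chosen so that the closure $X$ of $Z(f)$ satisfies \textup{(H)} for every nondegenerate $f$.
\end{lemma}

\begin{proof}
Choose a smooth projective refinement of the normal fan that leaves its unimodular cones unchanged \cite[Theorem~11.1.9]{CLS}. We use the Lefschetz theorem of \cite[\S3]{DK}: for a nondegenerate hypersurface in a $d$-dimensional torus with $d$-dimensional polytope, restriction from the torus is an isomorphism on $\rH^j$ for $j<d-1$.

In particular $\rH^2(Z(f),\Q)$ has weight four, so $\rH^2(X,\Q)$ restricts to zero on $Z(f)$. It is therefore spanned by the components of the divisors $X\cap D_\rho$. Let $F$ be the face of $\Delta$ on which $b_\rho$ vanishes. By transversality, $X\cap D_\rho$ has a dense open subset that is the product of a torus and a nondegenerate hypersurface with polytope $F$. This is empty if $\dim F=0$ and irreducible if $\dim F\ge2$. If $F$ is an edge, its normal cone has been subdivided, so $F$ is primitive and the hypersurface is a single point. Thus each nonempty $X\cap D_\rho$ is irreducible, which gives (H).
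\end{proof}

\section{The quantum connection}

We now isolate the property of rational threefolds that $X$ will violate. The argument follows the pattern of \cite{KKPY,Cai,CCKKM}, keeping track of a lattice inside the connection.

\subsection{Formal connections: a short reminder}

Let $K$ be an algebraically closed field of characteristic zero. A \emph{connection} is a finite-dimensional $K((z))$-vector space $N$ with a $K$-linear operator $\theta$ such that $\theta(hn)=zh'n+h\,\theta n$. We use two standard facts; see \cite[Chapter~3]{PS} for the formal theory.

First, $N$ is regular singular with rational exponents if and only if it has a \emph{$V$-filtration}. This is a decreasing filtration by $\theta$-stable $K[[z]]$-lattices $V^w$, $w\in\Q$, with a discrete set of jumps, such that $zV^w=V^{w+1}$ and $\theta-w$ is nilpotent on $V^w/V^{>w}$. It is unique, and every morphism of connections preserves it.

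Second, call a lattice $E\subset N$ an \emph{F-lattice} if $z\theta E\subset E$. An F-lattice splits uniquely as a direct sum of F-lattices $E_\lambda$, $\lambda\in K$, such that $z\theta-\lambda$ is nilpotent on $E_\lambda/zE_\lambda$.

\begin{definition}
An F-lattice $E$ is \emph{curve-bounded} if, for each $\lambda$, the connection $(E_\lambda[z^{-1}],\theta-\lambda/z)$ has a $V$-filtration and $E_\lambda\subset V^{-1/2}$.
\end{definition}

By the two uniqueness statements, a direct sum is curve-bounded if and only if each summand is. The property is also unaffected by adding a constant multiple of $1/z$ to $\theta$, or by passing to a larger algebraically closed field.

\begin{lemma}\label{lem:bound}
Let $E$ be curve-bounded, let $N$ have a $V$-filtration, and let $c\in\Q$. If $\varphi\colon E[z^{-1}]\to N$ is $K((z))$-linear and $\theta\varphi=\varphi(\theta+c)$, then $\varphi(E)\subset V^{c-1/2}N$.
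\end{lemma}

\begin{proof}
The image of $E_\lambda[z^{-1}]$ is regular singular for both $\theta$ and $\theta-\lambda/z$. Taking determinants shows that it is zero unless $\lambda=0$. On $E_0[z^{-1}]$ the map shifts the $V$-filtration by $c$.
\end{proof}

\subsection{The generic quantum connection}

Let $Z$ be a smooth projective variety, $\Hev(Z)$ its even complex cohomology, and $\NE(Z)$ its monoid of effective numerical curve classes, with Novikov monomials $Q^\beta$. Write $\deg$ for the operator equal to $j$ on $\rH^{2j}$. For a parameter $\tau=\tau_0+\tau_2+\tau_{\ge4}$ in $\Hev(Z)$, split by cohomological degree, the quantum connection in the $z$-direction is
\[
\theta_\tau=z\partial_z-z^{-1}(\Eu\star_\tau)+\deg-\tfrac12\dim Z,\qquad\Eu=c_1(Z)+(1-\deg)\tau .
\]

Let $u$ be homogeneous coordinates on the part of $\Hev(Z)$ of degree at least four. Give $Q^\beta$ degree $c_1(Z)\cdot\beta$, and give a coordinate on $\rH^{2j}$ degree $1-j$. Let $R_Z$ be the integral domain spanned by the homogeneous series $\sum_\beta Q^\beta F_\beta(u)$; each $F_\beta$ is a polynomial. By the dimension axiom, $\theta_u$ is defined over $R_Z$. Let $K_Z$ be an algebraic closure of the fraction field of $R_Z$.

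\begin{definition}
The \emph{generic quantum connection} of $Z$ is the F-lattice
\[
E_Z=\big(\Hev(Z)\otimes K_Z[[z]],\ \theta_u\big).
\]
\end{definition}

\begin{lemma}\label{lem:generic}
Let $S=k[[Q,t]]$, where $k\supset\C$ is a field and $Q$ is the Novikov variable of $Z$, or of a smooth projective variety whose monoid of curve classes contains $\NE(Z)$. Let $\tau\in\Hev(Z)\otimes S$. Suppose that, at $Q=t=0$, the class $\tau_2$ vanishes and $\partial\tau_{\ge4}/\partial t$ is surjective. Then $\theta_\tau$ is curve-bounded, over any algebraically closed field containing $S$, if and only if $E_Z$ is.
\end{lemma}

\begin{proof}
By the string and divisor equations, $\theta_\tau+\tau_0/z$ is obtained from $\theta_u$ by the homomorphism
\[
R_Z\to S,\qquad Q^\beta\mapsto Q^\beta e^{\tau_2\cdot\beta},\qquad u\mapsto\tau_{\ge4}.
\]
It suffices to prove that this map is injective. In a nonzero series $\sum Q^\beta F_\beta(u)$, choose $\beta$ of least degree against an ample class with $F_\beta\ne0$. The coefficient of $Q^\beta$ in the image is a unit times $F_\beta(\tau_{\ge4}|_{Q=0})$. This is nonzero, because the hypothesis on the derivative makes the components of $\tau_{\ge4}|_{Q=0}$ algebraically independent over $k$.
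\end{proof}

\subsection{An obstruction in dimension three}

We state the blowup formula with the odd variables set to zero. This is allowed because its maps preserve parity \cite[\S2]{Iri26}.

\begin{theorem}[Iritani {\cite[Theorem~5.18]{Iri23}}]\label{thm:iritani}
Let $\pi\colon\widetilde Z\to Z$ be the blowup of a smooth connected center $W$ of codimension $c\ge2$, with exceptional divisor $D$. Let $t$ be the coordinates of $\widetilde\tau\in\Hev(\widetilde Z)$, and put $S=\C(\mathfrak q^{1/(2c-2)})[[Q,t]]$. Send the Novikov monomial of $\beta\in\NE(\widetilde Z)$ to $Q^{\pi_*\beta}\mathfrak q^{-D\cdot\beta}$, and those of $W$ to suitable monomials in $Q$ and $\mathfrak q$. There are $\tau\in\Hev(Z)\otimes S$ and $\varsigma_1,\dots,\varsigma_{c-1}\in\Hev(W)\otimes S$ such that
\[
\theta_{\widetilde\tau}\cong\theta_\tau\oplus\theta_{\varsigma_1}\oplus\dots\oplus\theta_{\varsigma_{c-1}}\qquad\text{over }S[[z]].
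\]
At $Q=t=0$, the Jacobian of $(\tau,\varsigma_1,\dots,\varsigma_{c-1})$ with respect to $t$ is invertible, and $\tau$ has no component of degree less than four.
\end{theorem}

\begin{proposition}\label{prop:obstruction}
If $Z$ is a rational smooth projective threefold, then $E_Z$ is curve-bounded.
\end{proposition}

\begin{proof}
Suppose first that $\Eu\star$ has distinct eigenvalues. Its eigenvectors are orthogonal for the Poincar\'e pairing, while $\deg-\frac12\dim Z$ is skew-adjoint. The latter operator therefore has zero diagonal in the eigenbasis. Each summand $E_\lambda$ then has rank one and exponent zero, so the lattice is curve-bounded. This covers a point, $E_{\PP^3}$, and $\PP^1$ with any nonzero Novikov parameter.

Next let $W$ be a curve of genus $g\ge1$, with point class $p$. Its quantum product is the cup product. After removing the scalar $\tau_0/z$,
\[
\theta(1)=-\tfrac12\cdot1-(2-2g)z^{-1}p,\qquad\theta(z^{-1}p)=-\tfrac12z^{-1}p .
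\]
Thus $V^{-1/2}$ is spanned by $1$ and $z^{-1}p$, and the lattice is again curve-bounded.

Now apply Theorem~\ref{thm:iritani} to a blowup of threefolds. The summands $\theta_{\varsigma_j}$ are curve-bounded by the cases just treated. By Lemma~\ref{lem:generic}, $\theta_\tau$ is curve-bounded if and only if $E_Z$ is. The same holds for $\theta_{\widetilde\tau}$ and $E_{\widetilde Z}$: the map $R_{\widetilde Z}\to S$ is injective, as one sees by setting $\widetilde\tau_2=0$. Hence $E_Z$ is curve-bounded if and only if $E_{\widetilde Z}$ is. Weak factorization \cite{AKMW} finishes the proof.
\end{proof}

\section{The hypergeometric module}

We return to the notation of Section~\ref{sec:toric}. We attach to $(Y,L)$ a hypergeometric system indexed by $P$, of the kind considered in \cite{BH,Iri11}, and then study its completion at the vertex of $C$.

\subsection{Generators and solutions}

Let $\NE(Y)$ be the set of lattice points in the Mori cone. For any cone $\sigma\in\Sigma$, a nef class is a nonnegative combination of the $D_\rho$ with $\rho\ge1$ and $v_\rho\notin\sigma$. Hence, for $\beta\in\rH_2(Y,\Z)$,
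\begin{equation}\label{eq:mori}
\beta_\rho\ge0\text{ for all }\rho\ge1\text{ with }v_\rho\notin\sigma\quad\Longrightarrow\quad\beta\in\NE(Y).
\end{equation}
In particular $\kappa(m)+\kappa(m')-\kappa(m+m')\in\NE(Y)$ for $m,m'\in P$.

Introduce variables $w_0,\dots,w_r$, and write $q^\beta=w^\beta$ for $\beta\in\rH_2(Y,\Z)$. The Laurent monomials $q^\beta w^{\kappa(m)}$, with $\beta\in\NE(Y)$ and $m\in P$, are distinct and closed under multiplication. Let $\cA$ be the $q$-adic completion of their $\C[z]$-span. Define
\[
g=\sum_{\rho=0}^rw_\rho,\qquad\cD_\rho=zw_\rho\partial_{w_\rho}+w_\rho,\qquad\nabla_\ell=\sum_{\rho=0}^r\ell(b_\rho)\cD_\rho,\qquad\theta=z\partial_z-z^{-1}g,
\]
where $\ell\in\Aff^\vee_\Q$. The $\cD_\rho$ commute with one another, the $z^{-1}\cD_\rho$ commute with $\theta$, and the $\nabla_\ell$ are $\C[z][[q]]$-linear. Set
\[
B=\cA\Big/\sum\nolimits_\ell\nabla_\ell\cA .
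\]
The operators $\cD_\rho$ act on $B$, and $\theta$ acts on $B[z^{-1}]$.

For $k\in\Z^{r+1}$ put
\[
G(k)=\prod_{\rho=0}^r\frac{\prod_{j\le0}(D_\rho+jz)}{\prod_{j\le k_\rho}(D_\rho+jz)}\in\rH^*(Y)[z^{\pm1}],\qquad I(w^k)=\sum_{\beta\in\rH_2(Y,\Z)}q^\beta G(\beta-k).
\]
The class $G(k)$ is divisible by $\prod_{k_\rho<0}D_\rho$. It therefore vanishes unless the $v_\rho$ with $\rho\ge1$ and $k_\rho<0$ span a cone. By \eqref{eq:mori}, only classes in $\NE(Y)$ occur in $I(w^{\kappa(m)})$. So $I$ extends to a $\C[z][[q]]$-linear map
\[
I\colon\cA\longrightarrow\rH^*(Y)[z^{\pm1}][[q]].
\]
On the target, let $\cD_\rho$ multiply the coefficient of $q^\beta$ by $D_\rho+\beta_\rho z$, and put
\[
\vartheta=z\partial_z-z^{-1}\sum_{\rho=0}^rD_\rho+\deg .
\]

\begin{proposition}\label{prop:I}
We have $I\cD_\rho=\cD_\rho I$ and $I\theta=\vartheta I$. The map $I$ factors through $B$ and is injective on $B$.
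\end{proposition}

\begin{proof}
Let $\epsilon_\rho$ be the standard basis of $\Z^{r+1}$. Then
\[
(D_\rho+k_\rho z)G(k)=G(k-\epsilon_\rho),\qquad(z\partial_z+\deg)G(k)=-\Big(\sum\nolimits_\rho k_\rho\Big)G(k).
\]
The first identity gives $I\cD_\rho=\cD_\rho I$. Summing it over $\rho$ and using the second gives $I\theta=\vartheta I$. The operator $\sum\ell(b_\rho)\cD_\rho$ vanishes on the target, by \eqref{eq:linear} and $\sum\beta_\rho b_\rho=0$. Hence $I$ factors through $B$.

Modulo $q$ and $z$, the ring $\cA$ is the Stanley--Reisner ring of $\Sigma$ with $w_0$ adjoined, and $\nabla_\ell$ is multiplication by $\sum\ell(b_\rho)w_\rho$. The quotient by these linear forms is $\rH^*(Y)$, with $w_\rho\mapsto D_\rho$. Choose monomials $w^{\kappa(m_j)}$ that map to a basis of $\rH^*(Y)$. By induction on the degree they generate $B$ modulo $q$ over $\C[z]$. By successive approximation in $q$ they generate $B$ over $\C[z][[q]]$.

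Modulo $q$, their images under $I$ are the classes $G(-\kappa(m_j))$. These are polynomial in $z$ and reduce to the chosen basis at $z=0$. The images of the generators are therefore linearly independent over $\C[z][[q]]$, which proves injectivity.
\end{proof}

\subsection{The Newton filtration}

Let $K$ be an algebraic closure of the fraction field of $\C[[q]]$. Fix a maximal cone of $\Sigma$. The four corresponding $b_\rho$, together with $b_0$, form a basis of $\Aff$. This choice splits $\Z^{r+1}$ as $\rH_2(Y,\Z)\oplus\Aff$, and we may write
\[
w_\rho=c_\rho\,y^{b_\rho},\qquad g=\sum\nolimits_\rho c_\rho\,y^{b_\rho}.
\]
Here $c_\rho=1$ for the five chosen indices, and the other $c_\rho$ are algebraically independent monomials in $q$. We obtain a ring homomorphism from $\cA$ to the ring $\cO$ of all series $\sum_{m\in P}h_m(z)y^m$ with $h_m\in K[[z]]$. On $\cO$ we have
\[
\nabla_\ell=z\partial_\ell+\partial_\ell g,\qquad\text{where}\quad\partial_\ell y^m=\ell(m)y^m .
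\]
Setting $B_0=\cO/\sum_\ell\nabla_\ell\cO$, we get a map $B[z^{-1}]\to B_0[z^{-1}]$ that commutes with $\theta$.

Give $z^jy^m$ the \emph{weight} $j+\nu(m)$. Let $V^w\subset B_0[z^{-1}]$ be the image of the elements of $\cO[z^{-1}]$ all of whose terms have weight at least $w$. The next result adapts arguments of Kouchnirenko \cite{Kou}, M.~Saito \cite{Sai} and Douai--Sabbah \cite{DS} to the cone $C$.

\begin{proposition}\label{prop:newton}
The module $B_0$ is free of finite rank over $K[[z]]$, and $V^\bullet$ is the $V$-filtration of $B_0[z^{-1}]$. If $a=a(\Delta)<2$, then the class of $w_0=y^{\one}$ lies in $V^a$ and not in $V^{>a}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a regular sequence.} Let $A$ be the graded ring of $K[P]$ for the filtration by $\nu$. It has basis $y^m$, $m\in P$. The product $y^my^{m'}$ is $y^{m+m'}$ if $m,m'$ lie in a common Newton cone, and zero otherwise. The set
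\[
\{(m,j)\in P\times\Z:j\le e\,\nu(m)\}
\]
consists of the lattice points of a rational polyhedral cone, so its monoid algebra is Cohen--Macaulay \cite{Hoc}. The ring $A$ is the quotient of this algebra by the monomial $(0,-1)$. Hence $A$ is Cohen--Macaulay of dimension five.

Let $\bar g\in A$ be the sum of the terms of $g$ of weight one. Let $\partial_1,\dots,\partial_5$ and $\nabla_1,\dots,\nabla_5$ correspond to a basis of $\Aff^\vee$. A point of $\operatorname{Spec}A$ other than the origin lies in the torus attached to a compact face $\delta$ of $\Gamma$. On this torus $\bar g$ restricts to $g_\delta=\sum_{b_\rho\in\delta}c_\rho y^{b_\rho}$, which is nonzero.

A common zero of the $\partial_ig_\delta$ is also a zero of $g_\delta$, because $g_\delta=\partial_\ell g_\delta$ when $\ell=1$ on $\delta$. After rescaling $y$ by five new indeterminates, all the coefficients $c_\rho$ become algebraically independent. Bertini's theorem then shows that no such zero exists. Thus $J=A/(\partial_1\bar g,\dots,\partial_5\bar g)$ is finite-dimensional, and the $\partial_i\bar g$ form a regular sequence.

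\emph{Step 2: the graded module.} Each $\nabla_i$ raises weights by at least one. Its leading part is $\bar\nabla_i=z\partial_i+\partial_i\bar g$, acting on $\gr\cO=A[z]$. By Step~1, the Koszul complex of the commuting operators $\bar\nabla_i$ has no higher homology modulo $z$. Multiplication by $z$ is therefore surjective on its higher homology, which then vanishes for degree reasons. It is also injective on the cokernel
\[
\bar B=A[z]\Big/\sum\nolimits_i\bar\nabla_iA[z].
\]
So $\bar B$ is free over $K[z]$, on any monomial basis $y^{n_1},\dots,y^{n_s}$ of $J$.

We claim that $\gr B_0=\bar B$. Suppose that $\eta=\sum\nabla_i\xi_i$ has weight at least $w$, and that the $\xi_i$ have weight at least $v$, with $v<w-1$. Their parts of weight $v$ satisfy $\sum\bar\nabla_i\bar\xi_i=0$. By exactness, $\bar\xi_i=\sum_j\bar\nabla_j\zeta_{ij}$ with $\zeta_{ij}=-\zeta_{ji}$ homogeneous. Replacing $\xi_i$ by $\xi_i-\sum_j\nabla_j\zeta_{ij}$ raises $v$ and does not change $\eta$. After finitely many steps $v\ge w-1$. The part of $\eta$ of weight $w$ then lies in $\sum\bar\nabla_iA[z]$, which proves the claim.

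Since $\cO$ is complete for the weight filtration, the $y^{n_i}$ form a $K[[z]]$-basis of $B_0$, and
\begin{equation}\label{eq:V}
V^w=\bigoplus_iz^{\lceil w-\nu(n_i)\rceil}K[[z]]\,y^{n_i}.
\end{equation}

\emph{Step 3: the action of $\theta$.} Let $z^jy^m$ have weight $w$. Choose a compact facet $\delta$ whose cone contains $m$, and put $\ell=\ell_\delta$. Since $\nabla_\ell y^m=0$ in $B_0$,
\[
(\theta-w)\,z^jy^m=\sum_\rho\big(\ell(b_\rho)-1\big)c_\rho\,z^{j-1}y^{m+b_\rho}.
\]
Every term on the right has weight at least $w$, so $V^w$ is $\theta$-stable. Consider a nonzero term of weight exactly $w$. Then $\nu(b_\rho)=1$, the points $m$ and $b_\rho$ lie in a common Newton cone, and $b_\rho\notin\delta$. The smallest Newton cone containing $m+b_\rho$ is therefore strictly larger than the smallest one containing $m$. This can happen at most five times in succession, so $\theta-w$ is nilpotent on $V^w/V^{>w}$.

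\emph{Step 4: the class of $y^{\one}$.} Suppose $1<a<2$. The ring $A$ is zero in degree $a-1$, since $\nu\ge1$ on $P\smallsetminus0$. Hence $y^{\one}\ne0$ in $J$. If $a=1$, the vanishing of $y^{\one}$ in $J$ would mean $y^{\one}=\partial_\ell\bar g$ for some $\ell\in\Aff^\vee\otimes K$. Such an $\ell$ would vanish on the primitive generators of the extremal rays of $C$, which are vertices of $\Gamma$ different from $\one$. These span $\Aff_\Q$, so this is impossible. In both cases we can include $y^{\one}$ among the $y^{n_i}$, and \eqref{eq:V} gives the last assertion.
\end{proof}

\section{The rationality criterion}

\subsection{The mirror theorem}

Assume (H), and write $i\colon X\hookrightarrow Y$ for the inclusion. By hard Lefschetz, $i^*$ is onto $\Hev(X)$. By Poincar\'e duality, $i_*$ is then injective on $\Hev(X)$. In particular $\NE(X)\subset\NE(Y)$.

Choose homogeneous polynomials $\Phi_0=1,\Phi_1,\dots,\Phi_h$ in $r$ variables such that the classes $\Phi_j(D_1,\dots,D_r)|_X$ form a basis of $\Hev(X)$. Introduce a variable $t_j$ for each $\Phi_j$ of degree at least two, and set
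\[
\Xi=\exp\Big(z^{-1}\sum\nolimits_jt_j\,\Phi_j(\cD_1,\dots,\cD_r)\Big).
\]
We take $Q^\beta=(-1)^{L\cdot\beta}q^\beta$ as the Novikov monomials of $X$.

Let $\mathsf M(\tau)=\mathrm{id}+O(z^{-1})$ be the fundamental solution of the quantum connection of $X$, as in \cite[\S2]{Iri23}. It equals $e^{\tau/z}$ at $Q=0$. It carries the connection in the $\tau$-directions to $\partial_\tau$, and the connection in the Novikov directions to the operators $z^{-1}\cD_\rho$. In the $z$-direction,
\begin{equation}\label{eq:M}
\mathsf M(\tau)\,\theta_\tau=\big(z\partial_z-z^{-1}c_1(X)+\deg-\tfrac32\big)\,\mathsf M(\tau).
\end{equation}

We use the mirror theorem of Givental and Coates--Givental \cite{CG07} in its big form.

\begin{theorem}[\cite{CK,Giv}; see also \cite{Wan}]\label{thm:mirror}
The series
\[
\mathbb I=\Xi\sum_{\beta\in\NE(Y)}Q^\beta\prod_{j=1}^{L\cdot\beta}(L+jz)\prod_{\rho=1}^r\frac{\prod_{j\le0}(D_\rho+jz)}{\prod_{j\le\beta_\rho}(D_\rho+jz)}\bigg|_X
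\]
lies on Givental's cone of $X$. That is, $\mathbb I=\mathsf M(\tau)\Upsilon$ for some $\tau\in\Hev(X)[[q,t]]$ vanishing at $q=t=0$ and some $\Upsilon\in\Hev(X)[z][[q,t]]$.
\end{theorem}

\begin{proposition}\label{prop:key}
If \textup{(H)} holds and $a=a(\Delta)<2$, then $E_X$ is not curve-bounded.
\end{proposition}

\begin{proof}
At $q=0$, Theorem~\ref{thm:mirror} gives $\tau=\sum t_j\Phi_j(D)|_X$ and $\Upsilon=1$. So Lemma~\ref{lem:generic} applies. It suffices to show that $\theta_\tau$ is not curve-bounded over an algebraic closure $K'$ of the fraction field of $K[[t]]$.

The differential equations for $\mathsf M$ give
\[
\Phi_j(\cD)\,\mathbb I=\mathsf M(\tau)\,e_j,\qquad e_j\in\Hev(X)[z][[q,t]],\qquad e_j\equiv\Phi_j(D)|_X\pmod{q,t}.
\]
Hence the $e_j$ form a basis, and $\theta_\tau e_j=z^{-1}\sum_kA_{kj}e_k$ with $A_{kj}\in\C[z][[q,t]]$.

The factor of $G(\beta-\epsilon_0)$ with $\rho=0$ equals $(-1)^{L\cdot\beta+1}L\prod_{j=1}^{L\cdot\beta}(L+jz)$. Since $i_*i^*$ is multiplication by $L$, we obtain
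\[
i_*\mathsf M(\tau)\,e_j=-I(\eta_j),\qquad\text{where}\quad\eta_j=\Xi\,\Phi_j(\cD)\,w_0\in B[z^{-1}][[t]].
\]
The class $\sum_{\rho\ge0}D_\rho$ restricts to $c_1(X)$, and $i_*$ raises $\deg$ by one. So \eqref{eq:M} gives
\[
\vartheta\,i_*\mathsf M(\tau)=i_*\mathsf M(\tau)\,\big(\theta_\tau+\tfrac52\big).
\]
By Proposition~\ref{prop:I}, applied to each coefficient in $t$, it follows that
\begin{equation}\label{eq:eta}
\theta\eta_j=\tfrac52\eta_j+z^{-1}\sum\nolimits_kA_{kj}\eta_k .
\end{equation}

Now map the $\eta_j$ to $B_0[z^{-1}][[t]]$. The operator $\cD_\rho$ multiplies a monomial $w^k$ by $zk_\rho+w_\rho$, so it raises weights by at least one. Consequently no operator $z^{-1}\Phi_j(\cD)$ occurring in $\Xi$ lowers weights. Since $w_0$ has weight $a$, every coefficient of $\eta_j$ in $t$ lies in the fixed lattice $V^a$. The order of the pole in $z$ is thus bounded independently of the order in $t$. We may therefore regard the $\eta_j$ as elements of
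\[
N=B_0\otimes_{K[[z]]}K'((z)),
\]
and \eqref{eq:eta} holds in $N$.

The $K'((z))$-linear map $\varphi\colon e_j\mapsto\eta_j$ satisfies $\theta\varphi=\varphi(\theta_\tau+\frac52)$. If $\theta_\tau$ were curve-bounded, Lemma~\ref{lem:bound} would give $\eta_0\in V^2N$. By \eqref{eq:V}, every coefficient of $\eta_0$ in $t$ would then lie in $V^2$. Its constant coefficient is $w_0$, and $a<2$. This contradicts Proposition~\ref{prop:newton}.
\end{proof}

\subsection{The classification and two consequences}

\begin{theorem}\label{thm:main}
Assume \textup{(H)}. Then $X$ is rational if and only if $K_Y+2X$ is not big, if and only if $\Delta$ has width one or projects onto $2\Delta_3$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:big} and Proposition~\ref{prop:comb}, each of the last two conditions is equivalent to $a(\Delta)\ge2$. They imply rationality by Proposition~\ref{prop:rational}. If $a(\Delta)<2$, then $X$ is irrational by Propositions~\ref{prop:key} and~\ref{prop:obstruction}.
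\end{proof}

\begin{corollary}\label{cor:polytope}
Let $f$ be nondegenerate with admissible Newton polytope $\Delta$. Then $Z(f)$ is rational if and only if $\Delta$ has width one or projects onto $2\Delta_3$. The second alternative does not occur for a simplex with primitive edges.
\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{lem:lefschetz} and Theorem~\ref{thm:main}. If a simplex projects onto $2\Delta_3$, then in suitable coordinates it has vertices $(0,h_0)$, $(2e_1,h_1)$, $(2e_2,h_2)$, $(2e_3,h_3)$. Two of the $h_i$ have the same parity, so the edge joining those two vertices is not primitive.
\end{proof}

\begin{corollary}\label{cor:contain}
Let $\Delta'$ be any lattice $4$-polytope. Suppose it contains an admissible lattice $4$-polytope $\Delta$ with $a(\Delta)<2$, such as an empty simplex not of width one. Then $Z(f')$ is irrational for very general $f'$ with Newton polytope $\Delta'$.
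\end{corollary}

\begin{proof}
Let $f$ be nondegenerate with polytope $\Delta$, and let $X\subset Y$ be the closure of $Z(f)$, as in Lemma~\ref{lem:lefschetz}. We first show that $X$ is not ruled. If $a(\Delta)=1$, then $K_Y+X$ is $\Q$-linearly equivalent to an effective invariant divisor. So a multiple of $K_X$ is effective, and $X$ is not ruled.

If $a(\Delta)>1$, the minimal model program for the plt pair $(Y,X)$ ends with a toric Mori fiber space $Y'\to T$. The transform $X'$ of $X$ is big, hence relatively ample. Its general fiber over $T$ is a klt log Fano variety, or a single point when $\dim T=3$. By \cite{Zha,GHS}, $X$ is rationally connected. A ruled rationally connected threefold is rational, so $X$ is not ruled by Theorem~\ref{thm:main}.

The generic hypersurface with polytope $\Delta'$ specializes to a divisor containing the closure of $Z(f)$ as a reduced component. By Matsusaka's theorem that ruledness passes to the components of a special fiber \cite[IV.1.6]{Kol96}, the geometric generic hypersurface is not ruled. The same then holds for a very general one.
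\end{proof}

\section{Examples}

We first compare the criterion with known cases. We then apply it to cyclic covers, and finally show that (H) is needed.

\begin{example}[Three classical Fano threefolds]
The spaces $\PP^4$, $\PP(1,1,1,1,2)$ and $\PP(1,1,1,2,3)$ have at most isolated singularities. The polytopes of the cubic threefold, the quartic double solid and the double Veronese cone are therefore admissible. As in Example~\ref{ex:degree}, one finds $a(\Delta)=5/3$, $3/2$ and $4/3$, which recovers their irrationality. For the cubic, $a(\Delta)-5/2=-5/6$ is one of the two exponents computed in \cite{CCKKM}.\exend
\end{example}

\begin{example}[Cyclic covers branched along five planes]\label{ex:cyclic}
Let $n\ge2$ and $\mu=(\mu_0,\dots,\mu_4)\in\N^5$ satisfy $n\mid\sum\mu_i$ and $\gcd(n,\mu_i,\mu_j,\mu_k)=1$ for distinct $i,j,k$. Let $X_{n,\mu}$ be the normalized cover $y^n=\prod x_i^{\mu_i}$ of $\{\sum x_i=0\}\subset\PP^4$. It is birational to the nondegenerate hypersurface $\sum x_i=0$ for the affine lattice
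\[
M=\Big\{u\in\Z^5+\Z\tfrac{\mu}{n}:\ \sum u_i=1\Big\},
\]
whose polytope is the simplex on the standard basis vectors. The length of an edge is the greatest common divisor of $n$ and the three $\mu_k$ not indexed by its endpoints. So all edges are primitive.

Record an affine function by its values at the five vertices. Then
\[
\Aff=\Big\{m\in\Z^5:\ n\text{ divides }\sum\mu_im_i\Big\}.
\]
The simplex has width one exactly when $\Aff$ contains a nonconstant vector of zeros and ones. Replacing $m$ by $\one-m$, we may assume that it has at most two ones. Corollary~\ref{cor:polytope} now gives the following result.\exend
\end{example}

\begin{theorem}\label{thm:cyclic}
The threefold $X_{n,\mu}$ is rational if and only if $n$ divides some $\mu_i$ or some $\mu_i+\mu_j$ with $i\ne j$.
\end{theorem}

\begin{example}[A cover of degree ten]
Take $n=10$ and $\mu=(1,1,5,6,7)$. By Theorem~\ref{thm:cyclic}, $X_{n,\mu}$ is irrational. The elements $(0,0,2,0,0)$, $(0,0,0,1,2)$ and $(2,2,0,1,0)$ of $P$ add up to $2\cdot\one$, so it is birational to a conic bundle over a rational surface.

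It is a quotient of a Fermat threefold, and its third cohomology has one dimension for each $k\in\Z/10$ with all $k\mu_i\ne0$. These are $k=1,3,7,9$. Its toric singularities lie over the ten double lines of the arrangement, whose preimages are rational curves. A toric resolution therefore has $b_3=4$. Its intermediate Jacobian is a principally polarized abelian surface, so the Clemens--Griffiths criterion gives no obstruction.\exend
\end{example}

\begin{example}[A polytope that is not admissible]\label{ex:fail}
The quartic
\[
x_0^4+x_1^4+x_2^4+y_0^2-y_1^2=0\qquad\text{in }\PP(1,1,1,2,2)
\]
is nondegenerate. It is rational, since its equation is linear in $y_0+y_1$ once $y_0-y_1$ is taken as a coordinate. Here $C$ is the positive orthant, $\one=(\frac14,\frac14,\frac14,\frac12,\frac12)$ and $\Aff=\Z^5+\Z\one$. The sum of the coordinates is at least $1$ on $P\smallsetminus0$, so $a(\Delta)\le7/4$ and $K_Y+2X$ is big.

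The edge joining $y_0^2$ and $y_1^2$ has length two, and its normal cone is of type $\frac12(1,1,1)$. The quartic has two singular points on the corresponding curve. The difference of their exceptional divisors is not restricted from $Y$, so (H) fails.\exend
\end{example}

\end{document}
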